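\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\cL}{\mathcal L}
\newcommand{\zb}{\bar z}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Holomorphicity of stable and area minimizing surfaces of finite genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the open Riemann surfaces of finite genus on which every stable branched minimal immersion into Euclidean space is holomorphic: they are exactly the parabolic surfaces of genus $0$. Every once-punctured torus has a stable non-holomorphic branched minimal immersion in $\R^5$ and a stable non-holomorphic minimal embedding in $\R^7$, both proper and of finite total curvature. This settles the genus $1$ case left open by Fraser and Schoen.

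In contrast, we prove that an area minimizing parabolic surface of any finite genus is holomorphic, which answers Micallef's question for surfaces of finite total curvature. We also remove parabolicity from Micallef's theorem in $\R^4$ for complete immersions of finite topology.
\end{abstract}
\maketitle

\section{Introduction}
By Wirtinger's inequality, a holomorphic curve minimizes area, and so it is stable. Micallef \cite{Mic} asked about the converse. Must an area minimizing surface in $\R^n$ lie in an even dimensional affine subspace, and be holomorphic there for some orthogonal complex structure? Following \cite{ST}, we call a surface with this property \textit{holomorphic up to a rigid motion}, or simply \textit{holomorphic}. All of our surfaces are connected and oriented. Most work on the question assumes only stability, and the following is known.
\begin{itemize}
\item In $\R^4$, complete stable parabolic surfaces are holomorphic \cite[Theorem I]{Mic}, even if they are branched \cite{MicNote}. See \cite{CKM} for a version in higher codimension.
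\item In $\R^n$, complete stable surfaces of genus $0$ and finite total curvature are holomorphic \cite[Theorem IV]{Mic}. Sagman and Thalmaier \cite{ST} extended this to all branched minimal immersions of $\C$, and to those of $\C\setminus P$ that are complete with finite total curvature around a discrete set $P$.
\item Arezzo, Micallef, and Pirola \cite{AMP} found stable non-holomorphic surfaces of genus $2$ and finite total curvature in $\R^{22}$.
\end{itemize}

Two stronger hypotheses have been studied. A surface is \textit{covering stable} if all of its finite covers are stable. Fraser and Schoen \cite{FS} proved that complete covering stable surfaces of genus $1$ and finite total curvature are holomorphic, and left open whether stability suffices. Their theorem was generalized in \cite{ST}, and then extended by Li and Wang \cite{LW} to all complete parabolic surfaces. For area minimizing currents, Morgan \cite{Mor} treated cones. Edelen, Franco Reyna, and Minter \cite{EFM} treated currents whose density at infinity is $2$, or whose tangent cone at infinity has multiplicity one. Covering stability is not a formal consequence of minimizing area, because a multiple of a minimizing current need not be minimizing.

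Our first theorem gives the exact range of validity, in finite genus, of the main theorems of \cite{ST}.

\begin{thm}\label{thm: classification}
Let $\Sigma$ be an open Riemann surface of finite genus. The following are equivalent.
\begin{enumerate}
\item For all $n$, every stable branched minimal immersion $\Sigma\to\R^n$ is holomorphic up to a rigid motion.
\item $\Sigma$ is parabolic and has genus $0$.
\end{enumerate}
When these fail, $\Sigma$ has a stable proper minimal embedding in some $\R^n$ that is not holomorphic. It can be chosen covering stable if $\Sigma$ is not parabolic, and of finite total curvature if $\Sigma$ is a finitely punctured compact surface.
\end{thm}

The implication from (2) to (1) needs no hypothesis at the ends. It follows from the method of Li and Wang, who point out that their argument applies in genus $0$, and we include the short proof. The new content is the converse. It also shows that the theorem of \cite{LW} fails on every non-parabolic surface of finite genus.

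In genus $1$ we can be explicit, and we reach the lowest possible dimension.

\begin{thm}\label{thm: torus}
Let $\Sigma$ be a once-punctured torus, with any conformal structure. There exist a branched minimal immersion $\Sigma\to\R^5$ and a minimal embedding $\Sigma\to \R^7$ that are proper, stable, of finite total curvature, and not holomorphic up to a rigid motion.
\end{thm}

So the question of Fraser and Schoen has a negative answer. By their theorem, the embedded examples are stable but not covering stable. For the branched examples, neither the genus nor the dimension can be lowered, by Theorem \ref{thm: classification} and \cite{MicNote}.

Stability therefore cannot answer Micallef's question in any positive genus. The question as he posed it does have a positive answer there.

\begin{thm}\label{thm: minimizing}
Let $\Sigma$ be a parabolic open Riemann surface of finite genus. A branched minimal immersion $F:\Sigma\to\R^n$ is area minimizing if and only if it is holomorphic up to a rigid motion.
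\end{thm}

Competitors may have any topology (see \S\ref{sec: basics}), although the proof uses only planar ones. Nothing is assumed about completeness, curvature, or the number of ends.

\begin{cor}\label{cor: algebraic}
Let $F:\Sigma\to\R^n$ be an area minimizing minimal immersion. Suppose that $F$ is complete with finite total curvature, or that $F$ is proper with quadratic area growth and $\Sigma$ has finite genus. Then, up to a rigid motion, $F(\Sigma)$ is an algebraic curve in some $\C^k\subset\R^n$.
\end{cor}
\begin{proof}
In the first case $\Sigma$ is a finitely punctured compact surface and $\partial F$ is meromorphic \cite{CO}. In the second, $\Sigma$ is parabolic by the logarithmic cut-off trick, and analytic curves with quadratic area growth are algebraic \cite{Sto}. In both cases Theorem \ref{thm: minimizing} applies.
\end{proof}

This is the finite genus case of the conjecture, suggested in \cite{EFM}, that area minimizing surfaces with quadratic area growth are algebraic.

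\begin{remark}
Parabolicity cannot be dropped from Theorem \ref{thm: minimizing}. Let $H:\D\to\R^3$ conformally parametrize a non-flat minimal graph over a convex domain, and let $G:\D\to\C^2$ be a proper holomorphic embedding. The area of a map to a product is at least the sum of the areas of its factors, with equality when both are conformal. Hence $(H,G)$ is a properly embedded area minimizing disk in $\R^7$. It is not holomorphic, by Lemma \ref{lem: product}.
\end{remark}

\begin{remark}
We have not removed the finite genus hypothesis from Theorem \ref{thm: classification} or Theorem \ref{thm: minimizing}. In particular, the conjecture from \cite{EFM} remains open for surfaces of infinite genus. We also do not know whether there are complete unbranched stable examples of finite total curvature in $\R^5$ or $\R^6$ that are not holomorphic.
\end{remark}

\subsection{On the proofs}
We write the second variation of area as a second variation of energy in which the conformal structure also varies. This point of view is that of Ejiri and Micallef \cite{EM} and of Markovi\'c and Sagman \cite{MS}. The resulting form is additive over products, so an unstable surface can be stabilized by adjoining a large holomorphic factor. The idea of looking for stable surfaces near holomorphic curves comes from \cite{AMP}. On a torus the form can be computed from the addition theorem for $\wp$, and one holomorphic coordinate turns out to be enough.

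For Theorem \ref{thm: minimizing}, we discard the compact part of $\Sigma$ and glue its ends into the Riemann sphere. The change in energy is non-negative, and it depends pluriharmonically on the gluing map. Harnack's inequality then forces the singular part of $F$ to be holomorphic. Two steps, the vanishing of the fluxes and the final calibration argument, are conformal versions of steps in \cite{EFM}.

\subsection{Complete surfaces in $\R^4$}
In $\R^4$, completeness can take the place of parabolicity. Non-parabolic surfaces have previously been treated under conditions on the Gauss map \cite{Mic, Sho}.

\begin{thm}\label{thm: R4}
Let $F:\Sigma\to\R^4$ be a complete stable minimal immersion, without branch points. If $\Sigma$ has finite topology, or if $F$ is covering stable, then $F$ is holomorphic up to a rigid motion.
\end{thm}

The theorem fails in $\R^5$, even for the disk (Remark \ref{rem: R5}). We do not know whether it holds for all complete stable immersions into $\R^4$.

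\section{Preliminaries}

\subsection{Branched minimal immersions}\label{sec: basics}
A branched minimal immersion is a non-constant conformal harmonic map $F$ from a Riemann surface $\Sigma$ to $\R^n$. It is \textit{area minimizing} if, for every smoothly bounded compact $\Omega\subset\Sigma$, no map from a compact oriented surface with the same oriented boundary values has smaller area than $F|_\Omega$.

We write $u\cdot v$ for the complex bilinear product on $\C^n$ and $|u|^2=u\cdot\bar u$. Integrands are written in a local coordinate $z=x+iy$, and we omit $dx\,dy$. For $W\in C_c^\infty(\Sigma,\R^n)$, put
\begin{equation}\label{eq: Q}
Q(W)=\int_\Sigma |W_z|^2-2\frac{|F_z\cdot W_z|^2}{|F_z|^2}.
\end{equation}
The area of $F+tW$ differs from that of $F$ by $2t^2Q(W)+o(t^2)$. Indeed, with $p=F_z+tW_z$, the area density is $2(|p|^4-|p\cdot p|^2)^{1/2}$, and one expands in $t$. Branch points are handled by dominated convergence: the density differs from $2|p|^2$ by at most $2|p\cdot p|^2/|p|^2\le 18t^2|W_z|^2$. Thus $F$ is \textit{stable} when $Q\geq0$.

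Now let $W$ be $\C^n$-valued. Adding $Q(\Re W)$ and $Q(\Im W)$, and using $\int|W_z|^2=\int|W_{\zb}|^2$, we obtain a form of Micallef's stability inequality:
\begin{equation}\label{eq: complex}
\int_\Sigma\frac{|F_z\cdot W_z|^2}{|F_z|^2}\le\int_\Sigma|W_{\zb}^\perp|^2 .
\end{equation}
Here $\perp$ denotes the component Hermitian-orthogonal to $F_z$.

\subsection{Weierstrass-Enneper data}
The $\C^n$-valued form $\partial F=F_z\,dz$ is holomorphic and satisfies $F_z\cdot F_z=F_z\cdot F_{zz}=0$. By \eqref{eq: Q}, stability depends only on the Gauss map $[F_z]$. The same is true of holomorphicity, by the following standard fact (compare \cite[\S 2.2]{ST}).

\begin{lem}\label{lem: isotropy}
A harmonic map $F:\Sigma\to\R^n$ is holomorphic up to a rigid motion if and only if $F_z(p)\cdot F_z(q)=0$ for all $p,q\in\Sigma$.
\end{lem}
\begin{proof}
Let $S$ be the span of the values of $F_z$. If $S$ is isotropic, then $S\oplus\bar S$ is the complexification of a real subspace, and this subspace has an orthogonal complex structure $J$ with $i$-eigenspace $S$. The equation $JF_z=iF_z$ says that $F$ is holomorphic. Conversely, the $i$-eigenspace of an orthogonal complex structure is isotropic.
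\end{proof}

\begin{lem}\label{lem: product}
Let $F:\Sigma\to\R^n$ be a branched minimal immersion and let $G:\Sigma\to\C^k$ be holomorphic. If $F$ is stable or covering stable, then so is $(F,G)$. Moreover, $(F,G)$ is holomorphic up to a rigid motion if and only if $F$ is.
\end{lem}
\begin{proof}
The inequality $|a+b|^2/(s+t)\le|a|^2/s+|b|^2/t$ gives
$$Q_{(F,G)}(W_1,W_2)\ge Q_F(W_1)+Q_G(W_2),$$
and $G$ is stable on every cover. The last claim follows from Lemma \ref{lem: isotropy}.
\end{proof}

\subsection{Surfaces of finite genus}\label{sec: potential}
We use the following classical facts \cite{AS, Boc, Ran}. An open Riemann surface is \textit{parabolic} if it has no Green function. Equivalently, there are $\chi_k\in C_c^\infty(\Sigma)$, eventually equal to $1$ on any compact set, with $\int|d\chi_k|^2\to0$.

An open surface of finite genus is of the form $X\setminus E$, where $X$ is a compact Riemann surface of the same genus and $E$ is compact. It is parabolic exactly when $E$ is polar. A polar compact set has zero length, so it is totally disconnected and does not separate. A non-polar compact set supports a probability measure with bounded logarithmic potential.

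Every open Riemann surface embeds properly and holomorphically in $\C^3$, the disk does so in $\C^2$, and holomorphic line bundles on open Riemann surfaces are trivial \cite{For}.

\section{Proof of the main theorems}

\subsection{The stabilization scheme}\label{sec: scheme}
Let $\cL$ be a holomorphic line bundle on a Riemann surface, and let $\gamma$ be a holomorphic section of $\cL\otimes\C^n$ with $\gamma\cdot\gamma=0$. Let $W$ be a map to $\R^n$ and let $\mu\,d\zb$ be an $\cL^{-1}$-valued $(0,1)$-form, both smooth and compactly supported. Define
$$
q_\gamma(W,\mu)=\int |W_z|^2-4\Re(\mu\gamma\cdot W_z)+2|\mu\gamma|^2 .
$$
If $\gamma$ has no zeros and represents the Gauss map of $F$, then
\begin{equation}\label{eq: Qq}
Q(W)=q_\gamma(W,\mu)\quad\text{for}\quad \mu=\overline{\gamma\cdot W_z}/|\gamma|^2.
\end{equation}
For a smooth compactly supported map $u$ to $\C^n$, and $U=u+\bar u$, integration by parts gives
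\begin{equation}\label{eq: parts}
\begin{gathered}
\int U_z\cdot W_{\zb}=2\Re\int u_{\zb}\cdot W_z,\\
\int|U_z|^2=2\int|u_{\zb}|^2+2\Re\int u_z\cdot u_{\zb}.
\end{gathered}
\end{equation}

\begin{lem}\label{lem: scheme}
Let $\kappa$ and $\eta$ be holomorphic sections of $\cL\otimes\C^l$ and $\cL\otimes\C^m$, with $\kappa\cdot\kappa=0$. Suppose there is a constant $C$ such that, for all compactly supported $\mu$ as above and $\C^m$-valued $w$,
\begin{equation}\label{eq: key}
\inf_\nu\int|(\mu-\nu_{\zb})\kappa|^2\le C\int|\mu\eta-w_{\zb}|^2,
\end{equation}
where $\nu$ ranges over compactly supported sections of $\cL^{-1}$. Then $q_\gamma\geq0$ for $\gamma=(\kappa,\Lambda\eta,-i\Lambda\eta)$, whenever $2\Lambda^2\geq C$.
\end{lem}
\begin{proof}
Write $W=(W_1,\Re w,\Im w)$. Using $\int|w_z|^2=\int|w_{\zb}|^2$, we find
$$
q_\gamma(W,\mu)=q_\kappa(W_1,\mu)+\int|w_{\zb}-2\Lambda\mu\eta|^2 .
$$
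Let $u=\nu\kappa$ and $U=u+\bar u$. Then $u_{\zb}=\nu_{\zb}\kappa$ and $\kappa\cdot u_z=0$. Expanding and using \eqref{eq: parts}, we get $q_\kappa(W_1,\mu)=q_\kappa(W_1-U,\mu-\nu_{\zb})$. Completing the square pointwise bounds the right side below by $-2\int|(\mu-\nu_{\zb})\kappa|^2$. Now apply \eqref{eq: key} to $\mu$ and $w/2\Lambda$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: classification}}

\begin{proof}[Proof that (2) implies (1)]
We use the test field of \cite{LW}. We may assume $\Sigma\subset\C$. Fix $a\in\Sigma$ and a function $\rho\in C_c^\infty(\Sigma)$ equal to $1$ near $a$. With $\chi_k$ as in \S\ref{sec: potential}, put
$$
W=\chi_k\,\frac{F_z(a)-\rho F_z}{z-a}.
$$
This is smooth. For large $k$ we have $W_{\zb}^\perp=(\chi_k)_{\zb}F_z(a)^\perp/(z-a)$, which tends to $0$ in $L^2$. On the other hand, $F_z\cdot W_z=-F_z\cdot F_z(a)/(z-a)^2$ wherever $\chi_k=1$ locally. By \eqref{eq: complex}, $F_z\cdot F_z(a)\equiv0$, and Lemma \ref{lem: isotropy} applies.
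\end{proof}

\begin{proof}[Construction of the examples]
Suppose that (2) fails. Write $\Sigma=X\setminus E$, let $g$ be the genus, and fix $p\in E$. Choose a meromorphic function $f$ on $X$ whose only pole is at $p$ and has order $d>2g$. Let $\cL=\mathcal O(2dp)$, let $\eta=(\eta_1,\dots,\eta_m)$ be a basis of $H^0(X,\cL)$, and set
$$
\kappa=(1-f^2,\ i(1+f^2),\ 2f),\qquad \gamma=(\kappa,\Lambda\eta,-i\Lambda\eta).
$$
The section $\eta$ has no zeros, and $\gamma(z)\cdot\gamma(z')=-2(f(z)-f(z'))^2$.

The meromorphic $1$-forms on $X$ with a pole only at $p$ form an infinite dimensional space. So there is a non-zero one, $\phi$, for which the finitely many periods of $\phi\eta_1,\dots,\phi\eta_m$ all vanish. Then $F=\Re\int\phi\gamma$ is a branched minimal immersion of $X\setminus\{p\}$ with Gauss map $[\gamma]$. It is not holomorphic, by Lemma \ref{lem: isotropy}. We now verify \eqref{eq: key} in two cases.

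\smallskip
\textit{Case 1: $\Sigma$ is parabolic, so that $g\geq1$.} We work on $X$, extending variations by zero. The left side of \eqref{eq: key} is the square of a seminorm on the finite dimensional Dolbeault group $H^1(X,\cL^{-1})$. The infimum over $w$ of the integral on the right is the squared Hodge norm of $[\mu\eta]\in H^1(X,\mathcal O)^m$. So it suffices to show that $[\mu]\mapsto[\mu\eta]$ is injective. By Serre duality, this means that the multiplication map
$$
H^0(X,K_X)\otimes H^0(X,\cL)\to H^0(X,K_X\otimes\cL)
$$
is onto. Since $g\geq1$, there are two holomorphic $1$-forms with no common zero. They give an exact sequence
$$0\to K_X^{-1}\otimes\cL\to\cL\oplus\cL\to K_X\otimes\cL\to0.$$
We have $H^1(X,K_X^{-1}\otimes\cL)=0$ because $2d>4g-4$, and surjectivity follows.

\smallskip
\textit{Case 2: $\Sigma$ is not parabolic.} We prove \eqref{eq: key} on an arbitrary cover of $\Sigma$, with $C$ independent of the cover. Fix a conformal metric of unit area on $X$. Let $\sigma$ be a probability measure on $E$ with bounded potential, and solve $\Delta\psi=1-\sigma$ on $X$. Then $\psi$ is bounded, and it is smooth with $\Delta\psi=1$ on $\Sigma$.

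Let $\mathcal N$ be the quotient of the trivial bundle $\C^m$ over $X$ by the line spanned by $\eta$. Its curvature is bounded. So, for a compactly supported section $s$ of $\mathcal N$ over the cover, the Bochner formula with weight $e^{t\psi}$ gives
$$
\int|\bar\partial s|^2e^{t\psi}\,dA\ge(c_1t-c_2)\int|s|^2e^{t\psi}\,dA,
$$
where $c_1,c_2>0$ depend only on the data on $X$. Fixing $t$ large, we obtain $\|s\|\le C\|\bar\partial s\|$ in $L^2$.

Given $\mu$ and $w$, write $w=\nu\eta+s$ with $s$ orthogonal to $\eta$, and let
$$
r=\mu\eta-w_{\zb}=(\mu-\nu_{\zb})\eta-s_{\zb}.
$$
The component of $s_{\zb}$ orthogonal to $\eta$ represents $\bar\partial s$ in $\mathcal N$, so $\|s\|\le C\|r\|$. The component along $\eta$ is bounded by $C|s|$, since $s_{\zb}\cdot\bar\eta=-s\cdot\overline{\eta_z}$. Hence $\|(\mu-\nu_{\zb})\eta\|\le C\|r\|$. As $|\kappa|\le C|\eta|$ on $X$, this proves \eqref{eq: key}.

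\smallskip
By Lemma \ref{lem: scheme} and \eqref{eq: Qq}, $F|_\Sigma$ is stable for large $\Lambda$, and it is covering stable in Case 2. Let $G$ be a proper holomorphic embedding of $\Sigma$ in some $\C^k$, given by meromorphic functions on $X$ if $E$ is finite. By Lemma \ref{lem: product}, $(F,G)$ is the required embedding. When $E$ is finite, its Gauss map extends to $X$, so its total curvature is finite.
\end{proof}

\subsection{Proof of Theorem \ref{thm: torus}}
Let $X=\C/\Gamma$ have area $|X|$, and let $\Sigma=X\setminus\{0\}$. With $\zeta$ the Weierstrass zeta function, Legendre's relation provides a constant $c$ such that
$$
Z(z)=\zeta(z)-cz-\frac{\pi}{|X|}\zb
$$
is $\Gamma$-periodic. As distributions, $Z_{\zb}=\pi\delta_0-\pi/|X|$ and $Z_z=-\mathrm{p.v.}\,\wp-c$.

\begin{lem}\label{lem: criterion}
Let $F:\Sigma\to\R^n$ be a branched minimal immersion whose Gauss map is represented by a holomorphic map $\gamma:\Sigma\to\C^n\setminus\{0\}$. Suppose that
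\begin{equation}\label{eq: M}
(\wp(z-z')+c)\,\gamma(z)\cdot\gamma(z')=\gamma(z)\cdot M\gamma(z')
\end{equation}
for a constant matrix $M$ of operator norm $\|M\|\le\pi/|X|$. Then $F$ is stable.
\end{lem}
\begin{proof}
Given $W$, take $\mu$ as in \eqref{eq: Qq}. Let $\xi=\mu\gamma$, let $m$ be the mean of $\xi$ over $X$, and let $u=\frac1\pi Z*\xi$. Then $\xi=u_{\zb}+m$. With $U=u+\bar u$, the identities \eqref{eq: parts} on $X$ give
$$
Q(W)=\int_X|W_z-U_z|^2+2|X||m|^2-2\Re\int_X u_z\cdot\xi .
$$
By \eqref{eq: M},
$$
\int_X u_z\cdot\xi=-\frac1\pi\iint(\wp(z-z')+c)\,\gamma(z)\cdot\gamma(z')\,\mu(z)\mu(z')=-\frac{|X|^2}{\pi}\,m\cdot Mm .
$$
Hence $Q(W)\ge2|X|\,(1-|X|\,\|M\|/\pi)\,|m|^2\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: torus}]
In this proof, $x=\wp(z)$ and $y=\frac{d\wp}{dz}(z)$, so that $y^2=4x^3-g_2x-g_3$. A prime denotes evaluation at $z'$. Put
$$
D=(x-x')^2,\qquad R=xx'(x+x')-\tfrac{g_2}{4}(x+x')-\tfrac{g_3}{2}.
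$$
The addition theorem for $\wp$ reads
\begin{equation}\label{eq: addition}
\wp(z-z')\,D=R+\tfrac12yy'.
\end{equation}
Regard $D$ and $R$ as symmetric tensors on the space of polynomials in $x$ of degree at most $2$. In the basis $1,x,x^2$,
$$
\det(R-\lambda D)=\det\begin{pmatrix}-g_3/2&-g_2/4&-\lambda\\-g_2/4&2\lambda&1\\-\lambda&1&0\end{pmatrix}=-\tfrac12(4\lambda^3-g_2\lambda-g_3).
$$
The three roots are distinct. So there is a basis $p_1,p_2,p_3$ with $D=\sum p_jp_j'$ and $R+cD=\sum\lambda_jp_jp_j'$, where the $\lambda_j$ are distinct. For $p=\sum t_jp_j$, the matrix of $R+cD+\frac12pp'$ in this basis has characteristic polynomial
$$
\prod_j(\lambda-\lambda_j)-\frac12\sum_jt_j^2\prod_{k\neq j}(\lambda-\lambda_k).
$$
By Lagrange interpolation, this can be any monic cubic. Choose $p$ so that its roots $\nu_1,\nu_2,\nu_3$ are distinct and $|\nu_k|<\pi/|X|$. A complex symmetric matrix with distinct eigenvalues is diagonalized by a complex orthogonal matrix. So there is a basis $h_1,h_2,h_3$ with
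$$
D=\sum h_kh_k',\qquad R+cD+\tfrac12pp'=\sum\nu_kh_kh_k'.
$$
Set $v=y-p(x)$ and
$$
\gamma=(h_1,\ h_2,\ h_3,\ \Lambda v,\ -i\Lambda v).
$$
Then $\gamma$ has no zeros on $\Sigma$, and $\gamma\cdot\gamma'=D$, which vanishes on the diagonal but not identically. By \eqref{eq: addition},
$$
(\wp(z-z')+c)\,\gamma\cdot\gamma'=\sum\nu_kh_kh_k'+\tfrac12(pv'+vp'+vv').
$$
Since $v=\gamma_4/\Lambda$ and $p$ is a combination of the $h_k$, this is \eqref{eq: M} with
$$M=\operatorname{diag}(\nu_1,\nu_2,\nu_3,0,0)+O(1/\Lambda).$$
Fix $\Lambda$ so large that $\|M\|<\pi/|X|$.

The elliptic functions whose only pole is at $0$, of order at most $9$, form a space of dimension $9$. Choose a non-zero one, $\phi$, for which the eight periods of $\phi\,(1,x,x^2,y)\,dz$ vanish. Then $F=\Re\int\phi\gamma\,dz$ is a branched minimal immersion $\Sigma\to\R^5$ of finite total curvature. It is stable by Lemma \ref{lem: criterion}, and not holomorphic by Lemma \ref{lem: isotropy}. It is proper because $G=F_4+iF_5$ is a non-constant elliptic function whose only pole is at $0$.

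To get an embedding, consider $(F,sx+ty):\Sigma\to\R^7$ for $(s,t)\in\C^2\setminus\{0\}$. By Lemma \ref{lem: product}, it is stable and not holomorphic. Since $(x,y)$ embeds $\Sigma$, it is an immersion for all but finitely many $[s:t]\in\mathbb{CP}^1$.

Suppose that $F(z)=F(z')$ with $z\neq z'$. Then $G(z)=G(z')$. Apart from finitely many, such pairs lie on countably many graphs $z'=\tau(z)$, where $\tau$ is a local biholomorphism with no fixed point. The real analytic map $F-F\circ\tau$ does not vanish identically, because the Gauss map $[\gamma]$ determines $(x,y)$ and so is injective. Its zero set therefore has measure zero, and so does the image of this set under $z\mapsto[x-x':y-y']$. Hence $sx+ty$ separates all double points of $F$ for almost every $[s:t]$.
\end{proof}

\begin{remark}
On the hexagonal torus $y^2=4x^3-1$ we have $c=0$, and one can take
$$
\gamma=\big(1-\lambda^2x^2,\ i(1+\lambda^2x^2),\ 2\lambda x,\ \lambda^3(y-1),\ -i\lambda^3(y-1)\big)
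$$
with $\lambda$ large. Indeed, for $v=y-1$ the right side of \eqref{eq: addition} is $xx'(x+x')+\frac12(vv'+v+v')$, which gives $\|M\|=O(1/\lambda)$.
\end{remark}

\subsection{Proof of Theorem \ref{thm: minimizing}}
Holomorphic maps are calibrated, so assume that $F$ is area minimizing. Write $\Sigma=X\setminus E$ with $E$ polar. As $E$ is totally disconnected, it has a neighborhood that is a finite disjoint union of open subsets of coordinate disks. We identify this neighborhood with an open subset of the unit disk $\D$.

Below, $V$ is a sufficiently small smoothly bounded neighborhood of $E$, with outward normal $\nu$. For a function $h$ harmonic near $E$, put
$$
T(h)=\frac1{2\pi}\int_{\partial V}(h\,\partial_\nu F-F\,\partial_\nu h)\,ds .
$$
By Green's identity this vector does not depend on $V$. We have $T(1)=0$, because $F$ is harmonic on the compact surface $X\setminus V$. Write $T=(T_1,\dots,T_n)$, and let $T^{(2)}=\sum_iT_i\otimes T_i$ act on functions of two variables.

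A \textit{chart} is an injective holomorphic map $\psi$ from a neighborhood of $E$ to $\C$. Given a chart, define
$$
F_\psi(\zeta)=T(\log|\zeta-\psi|).
$$
Since $T(1)=0$, this is harmonic on $\hat\C\setminus\psi(E)$, including at $\infty$. By Green's representation formula, $h_\psi=F_\psi\circ\psi-F$ extends harmonically across $E$. Set
$$
e(\psi)=\sum_iT_i(h_{\psi,i}).
$$
The difference $h_\psi-h_{\id}$ is obtained by applying $T$ in the variable $w$ to the pluriharmonic function $\log|(\psi(z)-\psi(w))/(z-w)|$. Therefore
\begin{equation}\label{eq: grunsky}
e(\psi)=e(\id)+T^{(2)}\Big(\log\Big|\frac{\psi(z)-\psi(w)}{z-w}\Big|\Big).
\end{equation}
In particular, $e$ is pluriharmonic along any holomorphic family of charts with a common domain.

\begin{lem}\label{lem: positive}
For every chart $\psi$, we have $e(\psi)\geq0$.
\end{lem}
\begin{proof}
Write $h=h_\psi$, and let $\mathcal D$ denote the Dirichlet integral. As $E$ is polar, there are smooth $\rho_k:V\to[0,1]$, equal to $1$ near $E$, with supports shrinking to $E$ and $\mathcal D(\rho_k)\to0$. Then $\mathcal D(\rho_kh)\to0$. Let $V_k$ be a smoothly bounded neighborhood of $E$ on which $\rho_k=1$. We compare $F$ on $\Omega_k=X\setminus V_k$ with
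\begin{equation}\label{eq: competitor}
F_k=F_\psi-(\rho_kh)\circ\psi^{-1}\quad\text{on}\quad\Omega_k'=\hat\C\setminus\psi(V_k).
\end{equation}
The two maps have the same boundary values. Since $F$ is conformal and area minimizing,
\begin{equation}\label{eq: comparison}
\mathcal D(F|_{\Omega_k})=2\operatorname{Area}(F|_{\Omega_k})\le2\operatorname{Area}(F_k)\le\mathcal D(F_k).
\end{equation}
By Green's identity, the parts outside $V$ and $\psi(V)$ contribute
$$
-\int_{\partial V}(F+h)\cdot\partial_\nu(F+h)+\int_{\partial V}F\cdot\partial_\nu F
$$
to $\mathcal D(F_k)-\mathcal D(F|_{\Omega_k})$. On $V\setminus V_k$ we have $F_k\circ\psi=F+(1-\rho_k)h$, so this part contributes
$$
2\int_{\partial V}h\cdot\partial_\nu F+\mathcal D\big((1-\rho_k)h|_V\big)=2\int_{\partial V}h\cdot\partial_\nu F+\int_{\partial V}h\cdot\partial_\nu h+o(1).
$$
The sum is $2\pi e(\psi)+o(1)$, and it is non-negative by \eqref{eq: comparison}.
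\end{proof}

Let $\alpha=\partial_zF_{\id}$. It is holomorphic on $\C\setminus E$ and vanishes at $\infty$, and $\alpha-F_z$ is holomorphic near $E$. For $k$ holomorphic near $E$, integration by parts along $\partial V$ gives the second of the formulas
\begin{equation}\label{eq: T}
\alpha(a)=\frac12T\Big(\frac1{a-z}\Big),\qquad T(k)=\frac1{\pi i}\int_{\partial V}k\,\alpha\,dz .
\end{equation}

\begin{lem}\label{lem: flux}
If $U\subset\C$ is a bounded open set with smooth boundary disjoint from $E$, then $\int_{\partial U}\alpha\,dz=0$.
\end{lem}
\begin{proof}
For $0<\epsilon<1$, let $\psi_\epsilon$ be the chart equal to $3+\epsilon z$ near $E\cap U$ and to $z$ near $E\setminus U$. By \eqref{eq: grunsky},
$$e(\psi_\epsilon)=|T(1_U)|^2\log\epsilon+O(1)\quad\text{as }\epsilon\to0.$$
Lemma \ref{lem: positive} forces $T(1_U)=0$. Now use \eqref{eq: T}.
\end{proof}

\begin{lem}\label{lem: integrable}
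For $|a|>3$, the function $\alpha(a)\cdot\alpha$ is integrable on $\D\setminus E$.
\end{lem}
\begin{proof}
Let $\mu\in C_c^\infty(\D\setminus E)$ with $|\mu|\le1$. For $\lambda\in\D$, let $\psi^\lambda$ be the homeomorphic solution of $\psi_{\zb}=\lambda\mu\psi_z$ on $\C$ with $\psi^\lambda=z+O(1/z)$ at $\infty$. We use the following properties \cite[Chapters 2 and 5]{AIM}. The map $\psi^\lambda$ is holomorphic in $\lambda$, it is conformal off the support of $\mu$, and $|\psi^\lambda|\le2$ on $\D$. Moreover, $\psi^\lambda=z+\lambda v+O(\lambda^2)$, where $v=\frac1{\pi z}*\mu$. Thus $v_{\zb}=\mu$ and $|v|\le2$.

For $t\in\D$, let $\varphi_t(\zeta)=\zeta+t/(\zeta-a)$. Since
$$
\frac{\varphi_t(\zeta)-\varphi_t(\zeta')}{\zeta-\zeta'}=1-\frac{t}{(\zeta-a)(\zeta'-a)},
$$
this map is injective on $\{|\zeta|\le2\}$. So $u(\lambda,t)=e(\varphi_t\circ\psi^\lambda)$ is a non-negative pluriharmonic function on $\D^2$, with $u(0,0)=e(\id)$. The Fourier coefficients of a non-negative function on a torus are bounded by its mean, and hence
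$$
|\partial_\lambda\partial_tu(0,0)|\le e(\id).
$$
This bound does not depend on $\mu$. By \eqref{eq: grunsky},
$$
\partial_tu(\lambda,0)=-\frac12\,T\Big(\frac1{\psi^\lambda-a}\Big)\cdot T\Big(\frac1{\psi^\lambda-a}\Big).
$$
Differentiating in $\lambda$ and using \eqref{eq: T},
$$
\partial_\lambda\partial_tu(0,0)=-\frac2{\pi i}\int_{\partial V}\frac{v\;\alpha(a)\cdot\alpha}{(z-a)^2}\,dz ,
$$
where $V$ is disjoint from the support of $\mu$. Apply Stokes' theorem on $\D\setminus V$. The integral over $\partial\D$ is bounded independently of $\mu$, so
$$
\Big|\int_\D\mu\,\frac{\alpha(a)\cdot\alpha}{(z-a)^2}\Big|\le C,
$$
with $C$ independent of $\mu$. Take the supremum over $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: minimizing}]
Fix $|a|>3$ and let $g=\alpha(a)\cdot\alpha$. By Lemma \ref{lem: integrable}, $g\in L^1_{\mathrm{loc}}(\C)$. By Lemma \ref{lem: flux} and Stokes' theorem, $\int g\varphi_{\zb}=0$ for every compactly supported Lipschitz function $\varphi$ that is locally constant near $E$.

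We claim that this holds for every $\varphi\in C_c^\infty(\C)$. Since $E$ has zero length, the set $\Re E\cup\Im E\subset\R$ has decreasing open neighborhoods $I_k$ whose measures tend to $0$. Put
$$
p_k(s)=\int_0^s1_{\R\setminus I_k},\qquad \varphi_k(x+iy)=\varphi(p_k(x)+ip_k(y)).
$$
The $\varphi_k$ are locally constant near $E$, uniformly Lipschitz, and supported in a fixed disk. Also $d\varphi_k\to d\varphi$ almost everywhere. The claim follows by dominated convergence.

By Weyl's lemma $g$ is entire. It vanishes at $\infty$, so $g=0$. By analytic continuation, $\alpha(a)\cdot\alpha(z)=0$ for all $a,z\in\C\setminus E$. By Lemma \ref{lem: isotropy}, $F_{\id}$ takes values in a translate of a subspace $S\subset\R^n$, and it is holomorphic for an orthogonal complex structure $J$ on $S$.

It remains to pass from $F_{\id}$ to $F$. Let $P$ be the orthogonal projection onto $S$, and let $\omega(v,w)=JPv\cdot Pw$. For a map $f$ to $\R^n$, define
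$$
\delta(f)=\frac12\mathcal D(f)-\int f^*\omega=\frac12\int|JPf_x-Pf_y|^2+|(1-P)df|^2 .
$$
Take the competitors \eqref{eq: competitor} for $\psi=\id$. The form $\omega$ is exact, so \eqref{eq: comparison} and Stokes' theorem give $\delta(F|_{\Omega_k})\le\delta(F_k)$. Since $F_{\id}$ is $J$-holomorphic,
$$\delta(F_k)\le C\,\mathcal D(\rho_kh_{\id})\to0.$$
The $\Omega_k$ exhaust $\Sigma$, so $\delta(F)=0$. That is, $F$ maps into a translate of $S$ and is $J$-holomorphic.
\end{proof}

\section{Complete surfaces in $\R^4$}
Let $F:\Sigma\to\R^4$ be a stable minimal immersion that is not holomorphic. Fix a nowhere vanishing holomorphic $1$-form on $\Sigma$, and use only coordinates $z$ in which it equals $dz$. Identify $\C^4$ unitarily with $\C^2\otimes\C^2$, in such a way that
$$(a\otimes b)\cdot(a'\otimes b')=\det(a,a')\det(b,b').$$
Then $F_z=a\otimes b$ for holomorphic maps $a,b:\Sigma\to\C^2\setminus\{0\}$, and the induced metric is $2|a|^2|b|^2|dz|^2$. By Lemma \ref{lem: isotropy}, neither $[a]$ nor $[b]$ is constant.

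Put $K_b=(\log|b|^2)_{z\zb}=|\det(b,b_z)|^2/|b|^4$, and let $\beta=b_z-(\log|b|^2)_z\,b$ be the part of $b_z$ orthogonal to $b$. Then
\begin{equation}\label{eq: beta}
|\beta|^2=K_b|b|^2,\qquad\beta_{\zb}=-K_bb,\qquad(\bar b/|b|^2)_{\zb}=\bar\beta/|b|^2 .
\end{equation}
Define $K_a$ and the corresponding vector for $a$ in the same way. Choose a coordinate disk $D$ on which each of these two vectors has a nowhere vanishing component. In particular, $K_a,K_b>0$ on $D$. The following lemma is a quantitative form of the argument for \cite[Theorem I]{Mic}.

\begin{lem}\label{lem: subcritical}
For each $\eta\in C_c^\infty(D)$ there is a constant $C$ such that, for all $u\in C_c^\infty(\Sigma,\C)$,
$$
\Big|\int u\eta\Big|^2\le C\int\frac{|u_{\zb}|^2}{|a|^2}\qquad\text{and}\qquad\Big|\int u\eta\Big|^2\le C\int\frac{|u_{\zb}|^2}{|b|^2}.
$$
If $F$ is covering stable, the same holds for compactly supported sections $u$ of any flat unitary line bundle, trivialized over $D$.
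\end{lem}
\begin{proof}
By symmetry it suffices to prove the first inequality. Let $a^*=(-\bar a_2,\bar a_1)/|a|^2$. Then $\det(a,a^*)=1$, so $a^*_{\zb}$ is parallel to $a$. Applying \eqref{eq: complex} to $W=f\,a^*\otimes b$ gives
$$
\mathcal Q(f):=\int\big(|f_{\zb}|^2-K_b|f|^2\big)\frac{|b|^2}{|a|^2}\geq0
$$
for all compactly supported $f$.

If $F$ is covering stable, this also holds for sections $f$ of a flat unitary line bundle (compare \cite[\S3]{LW}). When the holonomy is finite, lift to a finite cover. In general, write the connection as $d+i\sigma$ with $\sigma$ a closed real $1$-form. Since $H_1(\Sigma,\mathbb Z)$ is free, on any compact set $\sigma$ is a smooth limit of closed forms on $\Sigma$ that give finite holonomy.

Let $N(u)^2=\int|u_{\zb}|^2/|a|^2$ and $f_j=u\bar b_j/|b|^2$. By \eqref{eq: beta},
$$\mathcal Q(f_1)+\mathcal Q(f_2)=N(u)^2.$$
Choose $j$ so that $\beta_j$ has no zeros on $D$. For $\varphi\in C_c^\infty(D)$, \eqref{eq: beta} shows that the Hermitian form associated with $\mathcal Q$ satisfies
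$$
\mathcal Q(f_j,\varphi)=\int|a|^{-2}\Big(u_{\zb}\,\overline{b_j\varphi_{\zb}}+u\,\overline{(\beta_j\varphi)_{\zb}}\Big).
$$
By Cauchy-Schwarz, the left side is at most $N(u)\,\mathcal Q(\varphi)^{1/2}$ in modulus. The first term on the right is also $O(N(u))$. Hence
$$\Big|\int u\,|a|^{-2}\rho_z\Big|\le C_\rho N(u)\quad\text{for every }\rho\in C_c^\infty(D).$$
Take $\rho=|a|^2\theta_{\zb}$ with $\theta=\eta/K_a$. Then
$$
|a|^{-2}\rho_z=\big(\theta_z+(\log|a|^2)_z\,\theta\big)_{\zb}-\eta ,
$$
and one integration by parts finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: R4}]
Suppose that $F$ is not holomorphic. By \cite[Theorem I]{Mic}, $\Sigma$ is not parabolic. Let $p$ be the center of $D$.

We first choose a bounded holomorphic $f\not\equiv0$ with $f(p)=0$. If $\Sigma$ has finite topology, it is a compact surface minus finitely many points and at least one closed disk. We take for $f$ a meromorphic function whose only pole is inside that disk, minus its value at $p$. If instead $F$ is covering stable, let $g$ be the Green function with pole at $p$, and let $g^*$ be its multivalued conjugate. We take $f=e^{-g-ig^*}$, which is a section of a flat unitary line bundle.

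Let $\eta\in C_c^\infty(D)$ be radial about $p$, with $\int\eta=1$. The first inequality in Lemma \ref{lem: subcritical} and the Riesz representation theorem give a function $v$ with
$$
v_{\zb}=\eta,\qquad\int_\Sigma|v|^2|a|^2<\infty .
$$
On $D$, the function $v-\frac1{\pi z}*\eta$ is holomorphic. Outside a smaller disk, $\frac1{\pi z}*\eta=\frac1{\pi(z-p)}$. So, after changing $v$ on that smaller disk, we obtain a meromorphic function on $\Sigma$ whose only pole is a simple pole at $p$. Then $u=fv$ is holomorphic and not identically zero, and $\int|u|^2|a|^2<\infty$.

By completeness, there are compactly supported cut-offs $\chi_k$, equal to $1$ on $D$, with $|(\chi_k)_{\zb}|\le|a||b|/k$. Therefore
$$
\int\frac{|(\chi_ku)_{\zb}|^2}{|b|^2}\le\frac1{k^2}\int|u|^2|a|^2\to0 .
$$
The second inequality in Lemma \ref{lem: subcritical} now shows that $u=0$ on $D$, which is a contradiction.
\end{proof}

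\begin{remark}\label{rem: R5}
Let $(G_1,G_2):\D\to\C^2$ be a proper holomorphic embedding with $G_1$ non-constant, and let
$$H=\Re\int(1-z^2,\ i(1+z^2),\ 2z)\,dG_1.$$
Then $H$ has the Gauss map of Enneper's surface on the unit disk, which is stable \cite{BdC}. So $H$ is stable and not holomorphic. Since $|dH|$ is comparable to $|dG_1|$, the map $(H,G_2):\D\to\R^5$ is a complete immersion. By Lemma \ref{lem: product}, it is stable and not holomorphic.
\end{remark}

\end{document}
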